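\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,sectsty}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\sectionfont{\scshape\centering\fontsize{11}{14}\selectfont}
\subsectionfont{\scshape\fontsize{11}{14}\selectfont}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Conf}{\mathsf{Conf}}
\newcommand{\Sine}{\mathsf{Sine}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bg}{\boldsymbol{\gamma}}
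\newcommand{\bP}{\mathbf{P}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\defeq}{\overset{\mathrm{def}}{=}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\large\bf UNIQUENESS OF \(\Sine_\beta\): INVARIANT MEASURES\\ AND DETERMINISTIC BOUNDARY CONDITIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, for every \(\beta>0\), each invariant measure of infinite-dimensional Dyson Brownian motion is a mixture of dilated \(\Sine_\beta\) processes, possibly moving at constant speed. No reversibility, translation invariance, energy, density or moment condition is assumed. Solutions of the Dobrushin--Lanford--Ruelle (DLR) equations are invariant, so this contains the uniqueness theorem of Assiotis \cite{A}. We deduce that the finite-volume Gibbs measures converge to \(\Sine_\beta\), with all their correlation functions, for every admissible boundary condition of density one. This confirms a conjecture made in \cite{A} and extends a theorem of Kuijlaars and Mi\~na-D\'iaz from \(\beta=2\) to all \(\beta\).
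\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Setting and motivation}

The \(\Sine_\beta\) point process \cite{VV,KS}, normalised here to have intensity one, describes the bulk of a one-dimensional log-gas at inverse temperature \(\beta\). Dereudre, Hardy, Lebl\'e and Ma\"ida \cite{DHLM} showed that it solves the canonical DLR equations and asked whether these determine it. Assiotis \cite{A} proved that it is the only translation-invariant solution of finite renormalised energy. Chabredier and Lebl\'e \cite{CL} then replaced both hypotheses by a bound \(C\log^2(2+|I|)\) on the mean square discrepancy of intervals \(I\), and Assiotis and Suzuki \cite{AS} showed that \(\Sine_\beta\) is extremal among all solutions. In parallel, \(\Sine_\beta\) was characterised by its loop equations, by Bourgade and Huang \cite{BH} for rational \(\beta\) and by Riabov \cite{R} for all \(\beta\). There all moments are assumed finite and the density is built into the equations.

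Both the DLR and the loop equations are forms of detailed balance for Dyson Brownian motion,
\begin{equation}\label{EqDBM}
 \dd x_i=\sigma\,\dd B_i+\sum_{j\neq i}\frac{\dd t}{x_i-x_j},
 \qquad \sigma\defeq\sqrt{2/\beta}.
\end{equation}
Our first aim is to replace detailed balance by the weaker requirement that the law be invariant under \eqref{EqDBM}, and to drop every other hypothesis. Whether invariant measures must be Gibbs is a classical question, settled for low-dimensional short-range lattice systems by Holley and Stroock \cite{HS} and Fritz \cite{F}. Infinite systems \eqref{EqDBM} were constructed in \cite{Sp,O,KT,T,AL}. Katori and Tanemura \cite{KT} proved relaxation from the lattice for \(\beta=2\), and the equilibrium diffusion is ergodic for all \(\beta\) \cite{AS}. These results do not exclude other invariant measures.

Our second aim is uniqueness in the strong sense that the boundary condition is forgotten. It is conjectured in \cite[Section~1.1]{A} that the conditional correlation functions of a DLR solution in a growing interval tend to those of \(\Sine_\beta\), for which formulae are given in \cite{AN}. For \(\beta=2\) this follows from the work of Kuijlaars and Mi\~na-D\'iaz \cite{KM}, who treat deterministic boundary conditions by Riemann--Hilbert analysis. We prove the deterministic statement for every \(\beta\).

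\subsection{The equations and main results}

Let \(\Conf(\R)\) denote the locally finite counting measures on \(\R\), with the vague topology. Write \(\bg(f)=\sum_{x\in\bg}f(x)\) and \(\Lambda_p=[-p/2,p/2]\). We call \(\bg\) \emph{balanced} if
\[
 s_{\bg}(z)\defeq\lim_{p\to\infty,\ p\in\N}\ \sum_{x\in\bg\cap\Lambda_p}\frac1{x-z}
\]
exists at \(z=\ii\). Then \(\sum_{x\in\bg}(1+x^2)^{-1}<\infty\), and the limit exists for all \(z\notin\R\). We say that \(\bg\) has \emph{density} \(\rho\) if \(\bg([-R,R])/(2R)\to\rho\).

For balanced \(\bg\) and a bounded Borel set \(\Lambda\) of positive measure, the canonical Gibbs kernel keeps \(\bg\) outside \(\Lambda\) and resamples its \(n=\bg(\Lambda)\) interior points with density proportional to
\begin{equation}\label{EqKernel}
 \prod_{i<j}|x_i-x_j|^\beta\prod_{i=1}^n\omega(x_i),\qquad
 \omega(x)=\lim_{p\to\infty}\prod_{u\in\bg\cap(\Lambda_p\setminus\Lambda)}\Big|1-\frac xu\Big|^\beta .
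\end{equation}
(A factor with \(u=0\) is read as \(|x|^\beta\).) For \(\Lambda=[-R,R]\) we denote the resulting law by \(\sG_R^{\bg}\). A point process solves the \emph{DLR equations} if it is carried by balanced configurations and is preserved by all these kernels.

Balance is already part of \cite[Definition~2.2]{A}, which requires the cost of moving interior points to converge. Indeed, moving one point of a non-empty \(\bg\) to \(0\) and to \(\pm1\) shows that the principal value sums \(\sum_u\log(1\mp1/u)\) over distant points converge. Adding the two gives \(\sum u^{-2}<\infty\), and then \(\sum 1/u\) converges.

We describe \eqref{EqDBM} through the Stieltjes transform, which makes sense also in the presence of collisions. Let \(\HH\) be the upper half-plane and \(\cN\) the set of functions
\begin{equation}\label{EqNev}
 s(z)=\mathsf b+\cc z+\sum_{x\in\bg}\Big(\frac1{x-z}-\frac x{1+x^2}\Big),\qquad z\in\CC\setminus\R,
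\end{equation}
where \(\mathsf b\in\R\), \(\cc\geq0\), \(\bg\in\Conf(\R)\) and \(\sum_{x\in\bg}(1+x^2)^{-1}<\infty\). We give \(\cN\) the topology of locally uniform convergence. Put
\[
 \kappa\defeq\frac1\beta-\frac12,\qquad
 \ell\defeq\frac{s^2}2+\kappa s',\qquad
 \Gamma(z,w)\defeq\sum_{x\in\bg}\frac1{(x-z)^2(x-w)^2}.
\]
For a finite system \eqref{EqDBM} with an additional constant drift \(-v\), It\^o's formula shows that \(s_t(z)=v+\sum_i(x_i(t)-z)^{-1}\) satisfies
\begin{equation}\label{EqBurgers}
 \dd s_t(z)=\ell_t'(z)\,\dd t+\dd M_t(z),\qquad
 \dd\langle M(z),M(w)\rangle_t=\sigma^2\Gamma_t(z,w)\,\dd t,
\end{equation}
where the \(M(z)\) are continuous local martingales and the bracket is bilinear.

Let \(\cD\) consist of the functions \(F(s)=\Phi(s(z_1),\ldots,s(z_k))\) with \(z_j\in\HH\) and \(\Phi\in C_c^\infty(\CC^k)\). Put \(z_{k+j}=\bar z_j\), and let \(\partial_j,\partial_{k+j}\) be the holomorphic and antiholomorphic derivatives in the \(j\)-th variable. The generator of \eqref{EqBurgers} is
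\begin{equation}\label{EqGenerator}
 \cA F\defeq\sum_{j=1}^{2k}\ell'(z_j)\,\partial_j\Phi
 +\frac1\beta\sum_{j,l=1}^{2k}\Gamma(z_j,z_l)\,\partial_j\partial_l\Phi .
\end{equation}

\begin{defn}\label{DefInvariant}
A probability measure \(\bP\) on \(\cN\) is invariant if \(\E_\bP[\cA F]=0\) for all \(F\in\cD\). A point process is invariant if it is carried by balanced configurations and the law of \(s_{\bg}\) is invariant.
\end{defn}

The function \(\cA F\) is bounded, so no integrability condition is hidden here. Section~\ref{SectionOther} derives this property from the usual particle formulations of invariance.

Let \(\Sine_\beta^\rho\) be the dilation of \(\Sine_\beta\) with intensity \(\rho\), and let \(\Sine_\beta^0\) be the vacuum. For \(m=v+\ii\pi\rho\in\HH\cup\R\), let \(\bS_m\) be the law of \(v+s_{\bg}\) when \(\bg\) has law \(\Sine_\beta^\rho\).

\begin{thm}\label{ThmMain}
Let \(\beta>0\). A probability measure \(\bP\) on \(\cN\) is invariant if and only if
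\[
 \bP=\int\bS_m\,\nu(\dd m)
\]
for a probability measure \(\nu\) on \(\HH\cup\R\). In that case \(\nu\) is the law of \(\lim_{y\to\infty}s(\ii y)\).
\end{thm}

\begin{cor}\label{CorMain}
For a point process \(\bP\) the following are equivalent: \textup{(i)} \(\bP\) solves the DLR equations; \textup{(ii)} \(\bP\) is invariant; \textup{(iii)} \(\bP\) is a mixture of the processes \(\Sine_\beta^\rho\), \(\rho\geq0\).
\end{cor}

Finite energy forces density one \cite[Lemma~9.1]{A}, so \cite[Theorem~1.1]{A} follows. The laws \(\bS_m\) with \(m\in\HH\) and \(\Re m\neq0\) carry a current and violate detailed balance (Section~\ref{SectionOther}). Thus invariance on \(\cN\) is a strictly weaker condition.

\begin{thm}\label{ThmBoundary}
Let \(\beta>0\) and let \(\bg\) be any balanced configuration with density \(\rho\in(0,\infty)\). As \(R\to\infty\), \(\sG_R^{\bg}\) converges weakly to \(\Sine_\beta^\rho\). Moreover, for every \(k\), its \(k\)-point correlation function converges to that of \(\Sine_\beta^\rho\), uniformly on compact subsets of \(\R^k\).
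\end{thm}

By Corollary~\ref{CorMain}, this applies to almost every non-empty configuration of any DLR solution. The conjecture of \cite{A} follows.

\subsection{Strategy of proof}

An invariant law is the marginal of a solution of \eqref{EqBurgers} which is stationary in time (Section~\ref{SectionFlows}). We do not need uniqueness of solutions. The analysis has three steps.

First, fix \(z\in\HH\) with \(\eta=\Im z\). The inviscid equation \(\partial_ts=ss'\), started from \(s_{-r}\), predicts a value for \(s_0(z)\). As \(r\) decreases this prediction is a semimartingale. As long as it corresponds to many particles on the scale \(\eta\), it moves by only \(O(1/\eta)\) over the whole past, whatever the configuration (Section~\ref{SectionLocalLaw}). Its limit as \(r\to\infty\) produces the parameter \(m\) (Section~\ref{SectionClassification}). The same estimate gives \(s_t(z)=m+O(1/\eta)\), a property we call regularity.

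Second, we drive two regular solutions \((x_i)\), \((y_i)\) by the same Brownian motions on \([-T,0]\). We consider the variance of \(x_i-y_i\) under a shrinking Poisson kernel evaluated at the midpoints \((x_i+y_i)/2\). With this choice the error caused by small gaps is a small multiple of the dissipation, so no level repulsion estimate is needed, even for \(\beta<1\). An elementary Poincar\'e inequality shows that at time \(0\) the two configurations are locally translates of each other.

Third, the translation is a difference of two independent phases read at time \(-T\), and each is asymptotically uniform modulo one. Hence the two laws agree (Section~\ref{SectionCoupling}).

Several ideas come from earlier work. Huang and Zhang \cite{HZ} characterised the Airy\(_\beta\) line ensemble by an equation like \eqref{EqBurgers} under a priori asymptotics. They recover the particle equations from the poles and couple two solutions. The inviscid equation is free convolution with the semicircle law \cite{Bi}, and its characteristics were used for local laws in \cite{HL}. Fixed-energy universality through coupling and a mesoscopic Gaussian shift is due to \cite{BEYY,LSY}. Following a weighted observable of the coupling along a characteristic is an idea of Bourgade \cite{Bo}. The moment bound in Section~\ref{SectionBoundary} follows the loop equation method of \cite{BMP}.

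\section{Setting and imported results}\label{SectionSetting}

Here we collect the analytic facts about \(\cN\) and the three external results that we use. Constants \(C\) may depend on \(\beta\).

\subsection{Nevanlinna functions}

Let \(\cN_0\subset\cN\) be the set where \(\cc=0\). For \(s\in\cN\), \(z,z'\in\HH\), \(\eta=\Im z\) and \(k\geq1\), formula \eqref{EqNev} gives
\begin{gather}
 |s^{(k)}(z)|\leq k!\,\eta^{-k}\Im s(z),\qquad \Gamma(z,\bar z)\leq\eta^{-3}\Im s(z),\label{EqBasic}\\
 |s(z)-s(z')|^2\leq|z-z'|^2\,\frac{\Im s(z)\Im s(z')}{\Im z\Im z'}.\label{EqPick}
\end{gather}
The function \(y\mapsto y\Im s(x+\ii y)\) is non-decreasing, with limit \(\bg(\R)\) if \(\cc=0\). Also \(s(\ii y)/(\ii y)\to\cc\) as \(y\to\infty\), and \(\cc\leq\Im s(\ii y)/y\).

The following facts are standard. Convergence of Nevanlinna functions implies vague convergence of their measures, and pointwise convergence is locally uniform. Each set \(\{s\in\cN:|s(z)|\leq K\}\) is compact. Thus \(\cN\) is a locally compact separable metric space, and the real functions in \(\cD\) form a dense subalgebra of \(C_0(\cN)\). Since \(\Gamma(z,w)=\partial_z\partial_w\frac{s(z)-s(w)}{z-w}\), we have \(\cA F\in C_c(\cN)\). We call \(s\) \emph{finite} if \(s=v+\sum_{i\leq n}(x_i-\cdot)^{-1}\). Finite functions are dense, since \(\cc z\) is approximated by placing \(\lfloor\cc n^2\rfloor\) points at \(n\) in \eqref{EqNev}.

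\begin{lem}\label{LemAbel}
If \(\bg\) is balanced, then \(s_{\bg}\in\cN_0\) and \(\Re s_{\bg}(\ii y)\to0\) as \(y\to\infty\). If it also has density \(\rho\), then \(s_{\bg}(y\,\cdot)\to\ii\pi\rho\) locally uniformly on \(\HH\).
\end{lem}

\begin{proof}
That \(\cc=0\) is clear. Let \(d_p\) be the sum of \(1/x\) over \(\bg\cap(\Lambda_p\setminus\Lambda_{p-1})\), \(p\geq2\), and let \(q_y(u)=u^2/(u^2+y^2)\). In that shell
\[
 \frac x{x^2+y^2}=\frac{q_y(p/2)}x+O\Big(\frac1{x^2+y^2}\Big).
\]
Hence \(\Re s_{\bg}(\ii y)=\sum_pd_pq_y(p/2)+o(1)\). This tends to zero by Abel summation, because \(\sum d_p\) converges. If the density exists, then
\[
 \Im s_{\bg}(\ii y)=\int_0^\infty\bg([-R,R])\frac{2Ry}{(R^2+y^2)^2}\,\dd R\longrightarrow\pi\rho,
\]
and Vitali's theorem concludes.
\end{proof}

\subsection{The drift of a linear statistic}

For finite \(s\) and smooth \(\phi\colon\R\to\CC\), set
\[
 \cB_\phi(s)\defeq\frac12\sum_{i,j}\frac{\phi(x_i)-\phi(x_j)}{x_i-x_j}+\bg(\kappa\phi'-v\phi),
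\]
with the quotient equal to \(\phi'\) on the diagonal. Then \(\cB_{f'}\) is the drift of \(\bg(f)\) in the finite system. For \(s\in\cN_0\), restrict \(\bg\) in \eqref{EqNev} to \([-n,n]\) and define \(\cB_\phi(s)\) as the limit for \(n\to\infty\). Fix a smooth \(\chi\colon\R\to[0,1]\), compactly supported in \((-1,1)\) and equal to one near \(0\).

\begin{lem}\label{LemB}
For \(s\in\cN_0\) this limit exists in the following cases.

\textup{(a)} Let \(\phi(x)=\int(x-z)^{-1}\mu(\dd z)\), where the complex measure \(\mu\) has bounded support and mass zero, and integrates all negative powers of \(|\Im z|\). Then \(\bg(\phi)=\int s\,\dd\mu\) and \(\cB_\phi=-\int\ell\,\dd\mu\).

\textup{(b)} Let \(\phi=O(|x|^{-3})\) and \(\phi'=O(|x|^{-4})\), and put \(\phi_R=\phi\,\chi(\cdot/R)\), \(R\geq1\). Then \(\cB_{\phi_R}(s)\to\cB_\phi(s)\) and \(|\cB_{\phi_R}(s)|\leq C_\phi(1+|s(\ii)|^2)\).
\end{lem}

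\begin{proof}
For finite \(s\) and \(\phi=(x-z)^{-1}\) one finds \(\cB_\phi=-\ell(z)+v^2/2\). Integration against \(\mu\) removes the constant, and (a) follows by dominated convergence.

For (b) put \(\psi=(1+x^2)\phi\). For finite \(s\) we have \(v=\Re s(\ii)-\sum x_i/(1+x_i^2)\), which gives
\[
 \cB_\phi=\frac12\sum_{x,y\in\bg}\frac{(1+xy)(\psi(x)-\psi(y))}{(x-y)(1+x^2)(1+y^2)}-\bg(\phi)\Re s(\ii)+\kappa\bg(\phi').
\]
Now \((x-y)/(1+xy)=\tan(\arctan x-\arctan y)\), and \(\psi\circ\tan\) is Lipschitz on \(\R/\pi\Z\). So the summand is at most \(C_\phi(1+x^2)^{-1}(1+y^2)^{-1}\), and the same holds for \(\phi_R\) uniformly in \(R\). Dominated convergence proves (b).
\end{proof}

Part (a) covers rational functions which are \(O(x^{-2})\) and have no real poles. By the Helffer--Sj\"ostrand formula it also covers \(\phi\in C_c^\infty\): take \(\mu=\pi^{-1}\bar\partial\tilde\phi\,\dd^2z\), where \(\tilde\phi\) is a compactly supported extension with \(\bar\partial\tilde\phi\) vanishing to infinite order on \(\R\). For these \(\phi\), the function \(\cB_\phi\) extends continuously to \(\cN\).

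\subsection{The imported results}

\begin{prop}\label{PropInputs}
\textup{(a)} \(\Sine_\beta\) is translation invariant, solves the DLR equations, and almost surely has density one \textup{(\cite{DHLM}; see \cite[Lemmas~2.9, 5.2 and 9.1]{A})}.

\textup{(b)} For every \(\beta>0\) and every ordered initial point, the finite system \eqref{EqDBM} has a global ordered solution, with each \(|x_i-x_j|^{-1}\) locally integrable in time \textup{\cite{CeL}}.

\textup{(c)} Let \(E\) be a locally compact separable metric space. Let \(A\) be a linear operator on \(C_0(E)\) which satisfies the positive maximum principle and whose domain is a dense algebra. If a probability measure \(\bP\) satisfies \(\E_\bP[AF]=0\) on this domain, then the martingale problem for \(A\) has a stationary solution with marginal \(\bP\) \textup{(Echeverr\'ia; \cite[Theorem~4.9.17]{EK})}.
\end{prop}

A configuration with a density has \(o(p)\) points in \(\Lambda_p\setminus\Lambda_{p-1}\), so for it the cutoff \(p\) may run through the reals. The kernels \eqref{EqKernel} then commute with dilations. Hence every \(\Sine_\beta^\rho\) solves the DLR equations, and by linearity so does every mixture of them.

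\section{From the DLR equations to invariance}\label{SectionIBP}

Integration by parts in a Gibbs kernel involves only compactly supported vector fields. In this section we remove that restriction without using any moments.

Let \(D_\phi=\sum_{x\in\bg}\phi(x)\partial_x\), so that \(D_\phi s(z)=-\sum_{x\in\bg}\phi(x)(x-z)^{-2}\). The density \eqref{EqKernel} is locally in \(W^{1,1}\) on \((-R,R)^n\). Therefore, under \(\sG_R^{\bg}\),
\begin{equation}\label{EqIBP}
 \E\big[F\cB_\phi+\beta^{-1}D_\phi F\big]=0
\end{equation}
for \(\phi\in C_c^\infty(-R,R)\) and every smooth function \(F\) of finitely many values of \(s\). For \(F\in\cD\) the integrand is bounded on \(\cN\). So every DLR solution satisfies \eqref{EqIBP} for all \(\phi\in C_c^\infty(\R)\) and \(F\in\cD\).

\begin{lem}\label{LemIBP}
Let \(\bP\) be carried by \(\cN_0\) and satisfy \eqref{EqIBP} for all \(\phi\in C_c^\infty(\R)\) and \(F\in\cD\). If \(\Re s(\ii y)\to0\) in probability, then \(\bP\) is invariant. In particular, DLR solutions are invariant.
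\end{lem}

\begin{proof}
By Lemma~\ref{LemB}, \eqref{EqIBP} extends to \(\phi(x)=(x-z)^{-2}-(x^2+y^2)^{-1}\), for which \(\cB_\phi=-\ell'(z)+y^{-1}\Im\ell(\ii y)\). Apply it to \(F\cdot\chi(\Re s(\ii y))\in\cD\) and let \(y\to\infty\). We have
\[
 y^{-1}\Im\ell(\ii y)=\Re s(\ii y)\,\frac{\Im s(\ii y)}y+\frac\kappa y\Im s'(\ii y).
\]
After multiplication by \(F\chi(\Re s(\ii y))\) this is bounded, and it tends to zero because \(\cc=0\). On the support of \(F\) we have \(|D_\phi s(\ii y)|\leq Cy^{-2}\), so the derivative of the cutoff disappears as well. Bounded convergence gives, for every \(z\notin\R\),
\[
 \E_\bP\Big[\ell'(z)\Phi+\beta^{-1}\sum_l\Gamma(z,z_l)\partial_l\Phi\Big]=0 .
\]
Replace \(\Phi\) by \(\partial_j\Phi\), take \(z=z_j\), and sum over \(j\). The last assertion uses Lemma~\ref{LemAbel}.
\end{proof}

\section{Dyson flows}\label{SectionFlows}

We now realise an invariant law by a stationary process, and recover the particle equations from \eqref{EqBurgers}.

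\begin{defn}
A flow is a continuous adapted \(\cN\)-valued process satisfying \eqref{EqBurgers}, on a half-line or on all of \(\R\). Equivalently, \(F(s_t)-\int^t\cA F(s_u)\,\dd u\) has martingale increments for all \(F\in\cD\).
\end{defn}

If \(s_t\) is a flow, \(\rho>0\) and \(v\in\R\), then so is
\begin{equation}\label{EqSymmetry}
 \rho^{-1}\big[s_{t/\rho^2}(z/\rho-vt/\rho^2)-v\big].
\end{equation}
A flow on \([0,\infty)\) conditioned on \(s_0\) is again a flow, for almost every \(s_0\).

\subsection{Compactness and stationary flows}

\begin{lem}\label{LemContain}
Let \(T>0\), \(0<\delta\leq1/(4T)\) and \(y>\sqrt{8|\kappa|T}\). Every flow satisfies
\[
 \PP\Big(\sup_{0\leq t\leq T}|s_t(\ii y)|\geq\delta y\Big)\leq\PP\big(|s_0(\ii y)|>\delta y/4\big)+\frac{CT}{\delta y^4}.
\]
Hence a flow started in \(\cN_0\) stays in \(\cN_0\). A sequence of flows whose initial laws converge to a law on \(\cN_0\) is tight, and its limit points are flows.
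\end{lem}

\begin{proof}
Until \(|s_t(\ii y)|/y\) reaches \(\delta\), \eqref{EqBasic} bounds the drift of \(s_t(\ii y)/y\) by \(\delta^2+2|\kappa|\delta y^{-2}\leq\delta/(2T)\), and the rate of its quadratic variation by \(\sigma^2\delta y^{-4}\). Doob's inequality gives the estimate. The second claim follows from \(\cc_t\leq|s_t(\ii y)|/y\). The estimate also gives compact containment. On compact sets the coefficients of \eqref{EqBurgers} are bounded, which gives tightness. The martingale problem passes to the limit because \(\cA F\in C_c(\cN)\).
\end{proof}

\begin{prop}\label{PropStationary}
Every invariant \(\bP\) is the marginal of a flow \((s_t)_{t\in\R}\) in \(\cN_0\) which is stationary in time.
\end{prop}

\begin{proof}
Take \(F=\Phi(s(\ii y)/y)\). By \eqref{EqBasic}, \(\cA F\) is bounded uniformly in \(y\geq1\), and it tends to \(\cc^2\frac{\dd}{\dd\cc}\Phi(\ii\cc)\) as \(y\to\infty\). Choose \(\Phi\) so that this derivative is non-positive on \([0,\infty)\) and negative on \((0,K)\), with \(K\) arbitrary. It follows that \(\bP(\cN_0)=1\).

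Next we check the positive maximum principle. Suppose that a real \(F\in\cD\) is maximal at \(s\) and that \(\cA F\geq\delta>0\) on an open neighbourhood \(U\) of \(s\). Choose \(G\in\cD\) vanishing off \(U\), with \(0\leq G\leq G(s)=1\). Run finite systems from \(s_0^n\to s\), and let \(\tau\) be the exit time from \(U\). For some \(t>0\) and all large \(n\),
\[
 \PP(\tau\leq t)\leq1-G(s^n_0)+t\|\cA G\|_\infty\leq\tfrac12 .
\]
Then \(\delta t/2\leq\E F(s^n_{t\wedge\tau})-F(s_0^n)\leq F(s)-F(s_0^n)\to0\), a contradiction. Applied to \(F=0\), this also shows that \(\cA F\) does not depend on the representation of \(F\).

Proposition~\ref{PropInputs}(c) now gives a stationary solution of the martingale problem. For real \(F\), \eqref{EqGenerator} gives \(\cA h(F)=h'(F)\cA F+h''(F)Q_F\) with \(Q_F\) bounded. Taking \(h\) quadratic and then quartic yields \(\E(F(s_t)-F(s_u))^4\leq C_F(t-u)^2\). So there is a continuous modification in the one-point compactification of \(\cN\). The proof of Lemma~\ref{LemContain} uses only the stopped process, and shows that this modification stays in \(\cN_0\). Stationarity extends it to \(t\in\R\).
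\end{proof}

\subsection{The particle equations}

\begin{lem}\label{LemParticles}
Let \((s_t)_{t\geq0}\) be a flow in \(\cN_0\). Suppose that its poles are enumerated by continuous adapted processes \(x_i\leq x_{i+1}\), indexed by \(\{1,\ldots,n\}\) or by \(\Z\). Then each \((x_{i+1}-x_i)^{-1}\) is locally integrable in time, and there are independent Brownian motions \(B_i\) such that
\[
 \dd x_i=\sigma\,\dd B_i+b_i\,\dd t,\qquad b_i\defeq\lim_{z\to x_i}\big[(x_i-z)^{-1}-s_t(z)\big].
\]
\end{lem}

\begin{proof}
By Lemma~\ref{LemB}(a) and the stochastic Fubini theorem, for \(f,g\in C_c^\infty\) the process \(\bg_t(f)\) has drift \(\cB_{f'}\), and its bracket with \(\bg_t(g)\) has rate \(\sigma^2\bg_t(f'g')\).

Fix finitely many labels. On either side of these particles, at distance between one and two, choose the midpoint of a largest empty interval. Stop when some particle has covered half the distance to one of these two points, and repeat. By continuity the stopping times tend to infinity. We may therefore work in a window containing a fixed set of particles \(u_1\leq\cdots\leq u_k\). By further stopping, time is bounded and \(r=s-\sum_a(u_a-\cdot)^{-1}\) is bounded on the window. A smooth function \(H(u)\) of linear statistics then has drift
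\begin{equation}\label{EqSymDrift}
 \frac1\beta\Delta H+\sum_{a<b}\frac{\partial_aH-\partial_bH}{u_a-u_b}-\sum_ar(u_a)\partial_aH,
\end{equation}
and the bracket of two such functions has rate \(\sigma^2\nabla H\cdot\nabla\tilde H\). By Newton's identities this applies to
\[
 H_\eps(u)=\eps\log\sum_{|A|=j}\exp\Big(\eps^{-1}\sum_{a\in A}u_a\Big),\qquad1\leq j\leq k,
\]
which tends uniformly to the sum of the \(j\) largest particles. Here \(p_a=\partial_aH_\eps\in[0,1]\) and \(\Delta H_\eps=\eps^{-1}\sum_ap_a(1-p_a)\). Since \(H_\eps\) is symmetric and convex, the Laplacian and all the quotients in \eqref{EqSymDrift} are non-negative. Their expected time integrals are therefore bounded uniformly in \(\eps\leq1\).

For \(j<k\) let \(d=u_{k-j+1}-u_{k-j}\). Where \(d=0\) we have \(\Delta H_\eps\to\infty\). Where \(d>0\), the quotient across this gap tends to \(1/d\). Fatou's lemma gives \(\int\dd t/d<\infty\). Each quotient is at most \(|u_a-u_b|^{-1}\), and \(\Delta H_\eps\leq C_k\eps^{-1}\ee^{-d/\eps}\leq C_k/d\). We can thus let \(\eps\to0\) by dominated convergence, and the Laplacian disappears. Taking differences in \(j\) gives the drift of each particle. L\'evy's theorem identifies the martingales.
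\end{proof}

\section{The local law}\label{SectionLocalLaw}

This section compares an arbitrary flow in \(\cN_0\) with the inviscid equation. The constants depend only on \(\beta\).

For \(s\in\cN_0\), \(r\geq0\) and \(z\in\HH\), there is a unique \(w=W_r(s;z)\in\HH\cup\R\) with
\[
 w=s(z+rw).
\]
Indeed, \(\zeta\mapsto z+rs(\zeta)\) maps \(\HH\) into \(\{\Im\zeta\geq\Im z\}\). If it had no fixed point, its Denjoy--Wolff point would be \(\infty\) and it would not decrease imaginary parts, which contradicts \(\cc=0\). Uniqueness is the Schwarz lemma, and continuity in \((s,r)\) is Hurwitz's theorem.

\begin{lem}\label{LemPrediction}
Fix \(t\) and \(z\in\HH\), and let \(\eta=\Im z\). For \(u\leq t\) put \(r=t-u\), \(w_u=W_r(s_u;z)\) and \(h=\eta+r\Im w_u\). Then \(w\) is a continuous semimartingale with \(w_t=s_t(z)\). While \(\eta\Im w\geq1\), its drift and the rate of its quadratic variation are at most
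\begin{equation}\label{EqRates}
 \frac{C\Im w}{\eta^{1/2}h^{3/2}}\qquad\text{and}\qquad\frac{C\Im w}{\eta h^2}.
\end{equation}
Consequently, for \(\lambda\geq1\) and a stopping time \(\vartheta\leq t\), on \(\{\eta\Im w_\vartheta\geq2\lambda\}\),
\begin{equation}\label{EqPredictionTail}
 \PP\Big(\sup_{\vartheta\leq u\leq t}\eta|w_u-w_\vartheta|\geq\lambda\ \Big|\ \mathscr F_\vartheta\Big)\leq C\ee^{-\lambda^2/C}.
\end{equation}
\end{lem}

\begin{proof}
Put \(\zeta=z+rw\), so that \(\Im\zeta=h\), and
\[
 S_k=\sum_{x\in\bg_u}(x-\zeta)^{-k},\qquad A_k=\sum_{x\in\bg_u}|x-\zeta|^{-k},\qquad J=1-rS_2 .
\]
We have \(A_2=\Im w/h\) and \(\Re S_2=A_2-2h^2A_4\), so
\begin{equation}\label{EqJ}
 \Re J=\eta/h+2rh^2A_4>0 .
\end{equation}
Thus \(\zeta\) is a simple zero of \(\zeta-z-rs_u(\zeta)\). Locally in time, \(\zeta\) and \(w\) are integrals over a fixed contour of smooth functions of \(s_u\) and \(s_u'\), so they are semimartingales. Apply the It\^o--Wentzell formula to \(w=s_u(\zeta)\), with \(\dd\zeta=-w\,\dd u+r\,\dd w\). The term \(ss'\) cancels, and
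\[
 \dd w=\frac{\dd M(\zeta)}J+\Big(\frac{2\kappa S_3}J+\frac{\sigma^2r^2S_3S_4}{J^3}+\frac{2\sigma^2rS_5}{J^2}\Big)\dd u .
\]
The rate of quadratic variation is \(\sigma^2q\), where \(q=A_4/|J|^2\). By \eqref{EqJ}, \(|J|^2\geq8\eta rhA_4\) and \(|J|\geq\eta/h\). Also \(A_4\leq\Im w/h^3\). Therefore
\[
 rq\leq\frac1{8\eta h},\qquad\eta q\leq\frac{\Im w}{\eta h},\qquad\text{and so}\qquad hq=\eta q+rq\Im w\leq\frac{2\Im w}{\eta h}.
\]
This is the second bound in \eqref{EqRates}. For the drift, Cauchy--Schwarz gives \(|S_3/J|\leq\sqrt{A_2q}\leq\sqrt2\,\eta^{-1/2}h^{-3/2}\Im w\). When \(\eta\Im w\geq1\), we also have
\[
 \frac{r^2|S_4|}{|J|^2}\leq\frac r{8\eta h}\leq\frac18,\qquad
 \frac{r|S_5|}{|J|^2}\leq\frac{rq}h\leq\frac{\Im w}{8h^2}.
\]
This gives the first bound.

Let \(b=\Im w_\vartheta\geq2\lambda/\eta\). Until \(\eta|w-w_\vartheta|\) reaches \(\lambda\), we have \(\Im w\in[b/2,3b/2]\). Integrating \eqref{EqRates} over \(r\geq0\) bounds the total drift by \(C/\eta\) and the quadratic variation by \(C/\eta^2\). The exponential martingale inequality gives \eqref{EqPredictionTail}.
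\end{proof}

\begin{defn}
Let \(m\in\HH\). A flow on \(\R\) is \(m\)-regular if there is \(C\) such that
\[
 \PP\big(\Im z\,|s_t(z)-m|>\lambda\big)\leq C\ee^{-\lambda^2/C}\qquad(t\in\R,\ z\in\HH,\ \lambda>0).
\]
\end{defn}

\begin{prop}\label{PropLocalLaw}
Let a flow start from a deterministic \(s_0\in\cN_0\). Suppose that \(t_n\to\infty\) and \(s_0(t_n\,\cdot)\to m\in\HH\) locally uniformly on \(\HH\). Then, for all \(t\in\R\), \(z\in\HH\) and \(\lambda>0\),
\begin{equation}\label{EqLocalLaw}
 \limsup_{n\to\infty}\PP\big(\Im z\,|s_{t_n+t}(z)-m|>\lambda\big)\leq C\ee^{-\lambda^2/C}.
\end{equation}
The processes \((s_{t_n+t})_t\) are tight, and their limit points are \(m\)-regular flows.
\end{prop}

\begin{proof}
By Hurwitz's theorem, \(W_{t_n+t}(s_0;z)\to m\). Let \(\lambda\geq1\) and \(\eta=\Im z\). If \(2\lambda<\eta\Im m\), then for large \(n\) \eqref{EqPredictionTail} gives \(\eta|s_{t_n+t}(z)-m|\leq2\lambda\) outside probability \(C\ee^{-\lambda^2/C}\).

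Otherwise apply this at \(z'=\Re z+\ii\eta'\), where \(\eta'=4\lambda/\Im m\). We obtain \(|s(z')-m|\leq\Im m/2\). By \eqref{EqPick} and \(\eta\Im s(z)\leq\eta'\Im s(z')\), we have \(\eta|s(z)-s(z')|\leq\eta'\Im s(z')\leq6\lambda\). Hence \(\eta|s(z)-m|\leq7\lambda\). This proves \eqref{EqLocalLaw}. The rest follows from Lemma~\ref{LemContain}.
\end{proof}

\section{The coupling estimate}\label{SectionCoupling}

The goal of this section is the following rigidity statement.

\begin{prop}\label{PropLiouville}
If \((s_t)\) is an \(m\)-regular flow, then \(s_0\) has law \(\bS_m\).
\end{prop}

By \eqref{EqSymmetry} we may take \(m=\ii\pi\), and all flows in this section are \(\ii\pi\)-regular. They lie in \(\cN_0\) by Lemma~\ref{LemContain}. Regularity and Cauchy's formula give, for \(q\geq1\) and \(\eta=\Im z\),
\begin{equation}\label{EqMoments}
 \|s_t(z)-\ii\pi\|_q\leq C_q\eta^{-1},\qquad\|s_t'(z)\|_q\leq C_q\eta^{-2}.
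\end{equation}

\subsection{Labels and truncation}

\begin{lem}\label{LemDiscrepancy}
Let \(I_x\) be the closed interval with endpoints \(0\) and \(x\), and let \(\eps>0\). With probability tending to one as \(T\to\infty\),
\[
 \big|\bg_t(I_x)-|x|\big|\leq(T+|x|)^\eps\qquad\text{for all }t\in[-T,0],\ x\in\R .
\]
\end{lem}

\begin{proof}
Equations \eqref{EqBurgers}, \eqref{EqBasic}, \eqref{EqMoments} and the Burkholder inequality give \(\|\sup_t|s_t(z)-\ii\pi|\|_q\leq C_q/\eta\) for \(\eta\geq1\), with the supremum over any unit time interval. From \(\arctan u=\frac\pi2\operatorname{sgn}u-\frac u{1+u^2}+O(\frac1{1+u^2})\) we get
\[
 \Big|\pi\bg(I_x)-\int_{I_x}\Im s(u+\ii)\,\dd u\Big|\leq C\big(|s(\ii)|+|s(x+\ii)|\big).
\]
Deform the segment \([\ii,x+\ii]\) into the other three sides of a rectangle reaching height \(1+|x|\). This gives \(\|\sup_t|\bg_t(I_x)-|x||\|_q\leq C_q\log(2+|x|)\). Markov's inequality with large \(q\), a union bound over integers \(x\) and unit time intervals, and monotonicity in \(x\) finish the proof.
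\end{proof}

From now on \(\eps=1/100\). By the lemma, there are at all times infinitely many particles on both sides of the origin. An increasing labelling by \(\Z\) at time \(-T\) therefore extends continuously to \([-T,0]\). Almost surely,
\begin{equation}\label{EqQualitative}
 |x_i(t)-i|\leq K(1+|i|)^\eps\qquad(i\in\Z,\ t\in[-T,0])
\end{equation}
for some finite random \(K\). Moreover \(s_t(z)=\lim_n\sum_{|j|\leq n}(x_j-z)^{-1}\), since the two sides differ by a constant and both tend to \(\ii\pi\) at \(\ii\infty\). So Lemma~\ref{LemParticles} gives \eqref{EqDBM}, with the sum taken symmetrically in \(j\).

The next lemma allows us to compute as in a finite system. Let \(e_i^n=\sum_{|j|>n}(x_i-x_j)^{-1}\), again summed symmetrically.

\begin{lem}\label{LemTruncation}
For fixed \(T\), almost surely,
\[
 \int_{-T}^0\sum_{|i|\leq n}(1+|i|)^{-3/2}|e_i^n|\,\dd t\longrightarrow0\qquad(n\to\infty).
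\]
\end{lem}

\begin{proof}
Constants may be random here. Let \(L=\lceil n^{1/4}\rceil\). For large \(n\), \(|i|\leq n\) and \(|j-i|>L\), \eqref{EqQualitative} gives
\[
 \Big|\frac1{x_i-x_j}-\frac1{i-j}\Big|\leq\frac{C(n+|j|)^\eps}{(i-j)^2},
\]
and the sum of the right side over such \(j\) is \(O(1)\). For \(|i|\leq n/2\) it follows that \(e_i^n=O((|i|+n^\eps)/n)\), so these labels contribute \(O(n^{-1/2})\). The other labels contribute at most \(Cn^{-3/2}(n\log n+F_n+F_{-n-1})\), where
\[
 F_k=\sum_{i\leq k<j,\ j-i\leq L}\frac1{x_j-x_i}.
\]
Now \(F_{k-1}-F_k=b_k+O(1)\) for \(|k|\leq n\), and \(F_0\leq L^2/(x_1-x_0)\). The integral of \(b_k\) is the increment of \(x_k-\sigma B_k\). Summing over \(k\), we get \(\int_{-T}^0(F_n+F_{-n-1})\,\dd t=O(n^{1+\eps})\) from \eqref{EqQualitative} and the law of large numbers.
\end{proof}

\subsection{The phase}

Fix \(\eta_0\geq1\). For \(t\leq0\) put \(\eta_t=\eta_0-\pi t\), \(z_t=\ii\eta_t\) and \(P(x)=\Im(x-z_t)^{-1}\). Define the phase
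\[
 \sa_t\defeq\frac1\pi\sum_{i\in\Z}\Big(\arctan\frac{x_i(t)}{\eta_t}-\arctan\frac i{\eta_t}\Big).
\]
Replacing \(x_i\) by \(x_{i+k}\) adds \(k\) to \(\sa_t\). So \(\sa_t\) modulo one does not depend on the labelling.

\begin{lem}\label{LemPhase}
We have
\begin{equation}\label{EqPhase}
 \pi\,\dd\sa_t=\theta_t\,\dd t+\sigma\sum_iP(x_i)\,\dd B_i,
\end{equation}
where \(\|\theta_t\|_2\leq C\eta_t^{-2}\) and \(\|\sum_iP(x_i)^2-\pi/(2\eta_t)\|_1\leq C\eta_t^{-2}\). For each integer \(k\neq0\), \(|\E\,\ee^{2\pi\ii k\sa_t}|\leq C_k/\eta_t\).
\end{lem}

\begin{proof}
Apply It\^o's formula to the sum over \(|i|\leq n\), and let \(n\to\infty\) using Lemma~\ref{LemTruncation}. The motion of the particles contributes the drift \(-\Im\ell(z_t)\), and that of \(\eta_t\) contributes \(\pi\Re s(z_t)\). Thus, with everything evaluated at \(z_t\),
\[
 \theta_t=-\Im\Big[\frac{(s-\ii\pi)^2}2+\kappa s'\Big],\qquad
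 \sum_iP(x_i)^2=\frac12\Big(\frac{\Im s}{\eta_t}-\Re s'\Big).
\]
The two bounds follow from \eqref{EqMoments}. Hence \(f(t)=\E\,\ee^{2\pi\ii k\sa_t}\) satisfies \(f'=-\pi\sigma^2k^2f/\eta_t+O_k(\eta_t^{-2})\) on \((-\infty,0]\). Since \(|f|\leq1\) and \(\int_{-\infty}^t\dd u/\eta_u=\infty\), we obtain \(|f(t)|\leq C_k\int_{-\infty}^t\eta_u^{-2}\dd u\).
\end{proof}

\subsection{Decay of the weighted variance}

Take two flows, with particles \(x_i\), \(y_i\) and phases \(\sa^x\), \(\sa^y\). Let \(T\) be large and \(\eta_0=T^{1/11}\). Choose the labels at time \(-T\) so that \(\alpha=\sa^x_{-T}\) and \(\alpha'=\sa^y_{-T}\) lie in \([0,1)\).

We couple the two systems on \([-T,0]\) by the Yamada--Watanabe construction \cite[Chapter~IV, Section~1]{IW}. That is, we identify their driving noises \((B_i)\) and make the systems conditionally independent given the noise. The \(B_i\) remain independent Brownian motions in the joint filtration. Since \(\alpha\) is independent of the noise, it is independent of the whole process \(y\).

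\begin{lem}\label{LemCoupling}
As \(T\to\infty\),
\[
 \max_{|i|\leq\eta_0}\big|x_i(0)-y_i(0)-\alpha+\alpha'\big|\longrightarrow0\quad\text{in probability}.
\]
\end{lem}

\begin{proof}
\emph{Step 1: localisation.} Put \(R_i=(T+|i|)^\eps\). We claim that, with probability tending to one,
\begin{equation}\label{EqRigid}
 |x_i(t)-i|\leq R_i\quad\text{and}\quad|y_i(t)-i|\leq R_i\qquad(i\in\Z)
\end{equation}
throughout \([-T,0]\). Use Lemma~\ref{LemDiscrepancy} with exponent \(\eps/2\). On its event, for each \(t\) there is an integer \(k\) with \(|x_{i+k}(t)-i|\leq C(T+|i|)^{\eps/2}\) for all \(i\). Then \(|\sa^x_t+k|\leq CT^{\eps/2}\). By \eqref{EqPhase}, \(\E\sup_t|\sa_t^x|^2\leq C\log T\). So with high probability \(|k|\leq CT^{\eps/2}\) for all \(t\), and the claim follows.

We work on the event that \eqref{EqRigid} holds at time \(-T\), up to the infimum \(\tau\) of the times at which it fails, with \(\tau=0\) if there are none. Write \(z=z_t\), \(\eta=\eta_t\), and
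\[
 \xi_i=\frac{x_i+y_i}2,\qquad g_i=x_i-y_i-\alpha+\alpha',\qquad P_i=P(\xi_i),
\]
\[
 \hat s=\sum_i\frac1{\xi_i-z},\qquad\Pi=\sum_iP_i,\qquad S=\sum_iP_ig_i,\qquad V=\sum_iP_ig_i^2 .
\]
Every \(x\) with \(|x-i|\leq R_i\) has \(|x-z|\) comparable to \(\eta+|i|\). Also
\begin{equation}\label{EqSums}
 \sum_iR_i^a(\eta+|i|)^{-b}\leq CT^{a\eps}\eta^{1-b}\qquad(0\leq a\leq3,\ 2\leq b\leq6).
\end{equation}
Comparison with \(\sum_i(i-z)^{-1}=\ii\pi\coth(\pi\eta)\) gives
\begin{equation}\label{EqHat}
 \hat s=\ii\pi+O(T^\eps/\eta),\qquad\Pi=\pi+O(T^\eps/\eta).
\end{equation}
By \eqref{EqSums} we also have \(V\leq CT^{2\eps}\).

\emph{Step 2: the drift of \(V\).} We compute with all indices restricted to \([-n,n]\). The omitted forces \(e_i^n\) of the two systems enter with coefficients at most \(C_T(1+|i|)^{-3/2}\), so by Lemma~\ref{LemTruncation} they disappear as \(n\to\infty\). Put
\[
 c_{ij}=\frac1{(x_i-x_j)(y_i-y_j)}>0,\qquad D_{ij}=c_{ij}(g_i-g_j)^2 .
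\]
Then
\[
 \dd g_i=\sum_{j\neq i}c_{ij}(g_j-g_i)\,\dd t,\qquad
 \dd\xi_i=\sigma\,\dd B_i+\sum_{j\neq i}c_{ij}(\xi_i-\xi_j)\,\dd t,
\]
and the choice of the midpoint gives the identity
\begin{equation}\label{EqMidpoint}
 c_{ij}(\xi_i-\xi_j)^2=1+\tfrac14D_{ij}.
\end{equation}
Use \(2g_i(g_j-g_i)=g_j^2-g_i^2-(g_i-g_j)^2\) and the symmetry of \(c_{ij}\). The pair terms in the drift of \(V\) then add up to
\[
 \sum_{i\neq j}c_{ij}g_i^2\big[P_j-P_i-P'(\xi_i)(\xi_j-\xi_i)\big]-\sum_{i\neq j}P_iD_{ij}.
\]
The square bracket equals \((\xi_i-\xi_j)^2\Im[(\xi_i-z)^{-2}(\xi_j-z)^{-1}]\). Insert \eqref{EqMidpoint}, and add the It\^o term and the term coming from \(\dot z=-\ii\pi\). The drift of \(V\) becomes
\[
 \sum_ig_i^2\Im\Big[\frac{\hat s-\ii\pi}{(\xi_i-z)^2}+\frac{2\kappa}{(\xi_i-z)^3}\Big]
 +\sum_{i\neq j}D_{ij}\Big[\Im\frac{g_i^2}{4(\xi_i-z)^2(\xi_j-z)}-P_i\Big].
\]
For large \(T\), uniformly in \(i\) and \(j\),
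\[
 \frac{g_i^2}{4|\xi_i-z|^2|\xi_j-z|}=\frac{g_i^2}{4\eta|\xi_i-z|}\sqrt{P_iP_j}\leq\frac{P_i+P_j}4 .
\]
So the second sum is at most \(-\frac14\sum_{i\neq j}D_{ij}(P_i+P_j)\). By \eqref{EqMidpoint},
\[
 c_{ij}(P_i+P_j)\geq\frac{P_iP_j}\eta\,\frac{|\xi_i-z|^2+|\xi_j-z|^2}{(\xi_i-\xi_j)^2}\geq\frac{P_iP_j}{2\eta}.
\]
This is the Poincar\'e inequality we need: the second sum is at most \(-(\Pi V-S^2)/(4\eta)\). Now let \(n\to\infty\). By \eqref{EqHat} the first sum is \(O(T^\eps V/\eta^2)\). For large \(T\) the drift of \(V\) is thus at most \(-\pi V/(5\eta)+S^2/(4\eta)\). Since \(\dot\eta=-\pi\), up to time \(\tau\),
\begin{equation}\label{EqGronwall}
 \dd\big(\eta^{-1/5}V\big)\leq\eta^{-6/5}S^2\,\dd t+\sigma\eta^{-1/5}\sum_iP'(\xi_i)g_i^2\,\dd B_i .
\end{equation}
The martingale here has bounded quadratic variation.

\emph{Step 3: the mean.} We have \(\pi(\sa^x_t-\sa^y_t)=\sum_i\int_{y_i}^{x_i}P\). By the midpoint rule and \eqref{EqSums}, this is \(\sum_iP_i(x_i-y_i)+O(T^{3\eps}\eta^{-2})\). With \eqref{EqHat} we obtain
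\[
 S=\pi(\sa_t^x-\sa_t^y-\alpha+\alpha')+O(T^\eps/\eta).
\]
Subtract the two equations \eqref{EqPhase}. The martingale part has rate of quadratic variation \(\sigma^2\sum_i(P(x_i)-P(y_i))^2\leq CT^{2\eps}\eta^{-3}\). Hence \(\E[S_t^2;\,t\leq\tau]\leq CT^{2\eps}\eta_t^{-2}\). Taking expectations in \eqref{EqGronwall} gives
\[
 \E\big[\eta_\tau^{-1/5}V_\tau\big]\leq CT^{2\eps}\big(T^{-1/5}+\eta_0^{-11/5}\big)\leq CT^{2\eps-1/5}.
\]
On \(\{\tau=0\}\) we have \(P_i\geq1/(C\eta_0)\) at time \(0\) for \(|i|\leq\eta_0\). Therefore
\[
 \E\Big[\sum_{|i|\leq\eta_0}g_i(0)^2;\ \tau=0\Big]\leq C\eta_0^{6/5}T^{2\eps-1/5}=CT^{2\eps-1/11}\longrightarrow0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropLiouville}]
Let \(f\in C_c^\infty(\R)\) be non-negative, and put
\[
 H_T(a)=\E\exp\Big(-\sum_if\big(y_i(0)-\alpha'+a\big)\Big),\qquad a\in[0,1].
\]
These functions depend only on the second flow. They are Lipschitz uniformly in \(T\), because the number of \(y_i(0)\) in a compact set is integrable. By Lemma~\ref{LemPhase}, \(\alpha\) converges in law to the uniform distribution. Lemma~\ref{LemCoupling}, \eqref{EqRigid} and the independence of \(\alpha\) and \(y\) give
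\[
 \E\exp\Big(-\sum_if(x_i(0))\Big)=\E H_T(\alpha)+o(1)=\int_0^1H_T(a)\,\dd a+o(1).
\]
The last integral does not involve the first flow. So \(\bg_0\), and with it \(s_0\), has the same law for all \(\ii\pi\)-regular flows.

It remains to exhibit one with marginal \(\bS_{\ii\pi}\). By Proposition~\ref{PropInputs}(a), Lemma~\ref{LemIBP} and Proposition~\ref{PropStationary}, there is a stationary flow with this marginal. By Lemma~\ref{LemAbel}, \eqref{EqLocalLaw} applies conditionally on almost every \(s_0\). Averaging over \(s_0\) and using stationarity shows that this flow is \(\ii\pi\)-regular.
\end{proof}

\section{Classification of the invariant laws}\label{SectionClassification}

We still have to show that stationarity by itself produces a density. Throughout, \((s_t)_{t\in\R}\) is a stationary flow in \(\cN_0\).

\subsection{The remote past}

Define the random set
\[
 \cM\defeq\{m\in\HH:\ s_{-r}(rm)\to m\text{ as }r\to\infty\}.
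\]

\begin{lem}\label{LemPast}
Almost surely on \(\{\bg_0(\R)=\infty\}\), the set \(\cM\) is non-empty.
\end{lem}

\begin{proof}
Use Lemma~\ref{LemPrediction} with \(t=0\) and \(z=\ii\eta\). Fix \(\lambda\geq1\), and let \(A=\{\eta\Im s_0(z)>3\lambda\}\). Let \(\vartheta\) be the first time in \([-n,0]\) with \(\eta\Im w\geq2\lambda\), or \(0\) if there is none. On \(A\), outside probability \(C\ee^{-\lambda^2/C}\), we have \(\eta|w_u-w_\vartheta|<\lambda\) on \([\vartheta,0]\). Then \(\eta\Im w_\vartheta>2\lambda\), which forces \(\vartheta=-n\). Letting \(n\to\infty\), we find that
\[
 G=A\cap\Big\{\sup_{u\leq0}\eta|w_u-w_0|\leq2\lambda\Big\}
 \quad\text{satisfies}\quad\PP(A\setminus G)\leq C\ee^{-\lambda^2/C}.
\]

On \(G\) there is an integer \(K\) with \(1\leq\eta\Im w_u\leq K\) for all \(u\leq0\). For each fixed \(K\), at times when these inequalities hold, the rates \eqref{EqRates} have deterministic bounds which are integrable over \((-\infty,0]\). Hence, almost surely on \(G\), \(w_{-r}\) converges to some \(m\in\HH\) as \(r\to\infty\). Since \(w_{-r}=s_{-r}(z+rw_{-r})\), \eqref{EqPick} gives \(m\in\cM\).

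Finally, \(\eta\Im s_0(\ii\eta)\to\bg_0(\R)\). Let \(\eta\to\infty\) and then \(\lambda\to\infty\).
\end{proof}

\begin{lem}\label{LemFinite}
Almost surely on \(\{\bg_0(\R)<\infty\}\), the function \(s_0\) is a real constant and \(s_t=s_0\) for all \(t\geq0\).
\end{lem}

\begin{proof}
Condition on a finite \(s_0\), with \(n\geq0\) poles and constant \(v\). Put \(N_t=y\Im s_t(\ii y)\). By \eqref{EqBasic}, the process \(ys_t(\ii y)\) has drift at most \((|s_t(\ii y)|/y+2|\kappa|y^{-2})N_t\) and rate of quadratic variation at most \(\sigma^2N_t/y^2\). Stop when \(N_t\) reaches \(n+1\) and use Lemma~\ref{LemContain}. We get \(\sup_{t\leq T}y|s_t(\ii y)-s_0(\ii y)|\to0\) in probability as \(y\to\infty\). So \(s_t\) is finite, with the same \(n\) and \(v\).

If \(n\geq1\), Lemma~\ref{LemParticles} shows that the centre of mass is a Brownian motion with constant drift. The conditional probability that all particles lie in \([-K,K]\) at time \(t\) then tends to zero as \(t\to\infty\). By stationarity,
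\[
 \PP\big(0<\bg_0(\R)<\infty\big)\leq\PP\big(\bg_0([-K,K])<\bg_0(\R)<\infty\big),
\]
and the right side vanishes as \(K\to\infty\).
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{ThmMain}}

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
Let \(\bP\) be invariant, and take the flow of Proposition~\ref{PropStationary}. By \eqref{EqPick}, \(\cM\) is unchanged by time shifts. If it contains two points, then every limit of \(s_{-r}(r\,\cdot)\) is a self-map of \(\HH\) with two fixed points, hence the identity, and \(\cM=\HH\). On \(\{\cM\neq\varnothing\}\), let \(\hat m\) be the only point of \(\cM\), or \(\ii\) if \(\cM=\HH\). This is a universally measurable, shift-invariant function of the path.

On this event, \((s_{-r},\hat m)\) and \((s_0,\hat m)\) therefore have the same law. So \(s_0(r\hat m)\to\hat m\) in probability there. Choose deterministic \(t_n\to\infty\) such that, almost surely on this event, \(s_0(t_nq\hat m)\to\hat m\) for every rational \(q>0\). By Vitali's theorem, \(s_0(t_n\,\cdot)\to\hat m\) locally uniformly.

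Together with Lemmas~\ref{LemPast} and \ref{LemFinite}, this shows that almost every \(s_0\) is either a real constant \(m(s_0)\) or satisfies \(s_0(t_n\,\cdot)\to m(s_0)\in\HH\). In both cases the conditional law of \(s_{t_n}\) given \(s_0\) converges to \(\bS_{m(s_0)}\). This is Lemma~\ref{LemFinite} in the first case, and Propositions~\ref{PropLocalLaw} and \ref{PropLiouville} in the second. Since \(s_{t_n}\) has law \(\bP\), we conclude that \(\bP=\int\bS_{m(s)}\,\bP(\dd s)\).

Conversely, for real \(m\) the measure \(\bS_m\) sits on a constant function, where \(\cA F=0\). For \(m=v+\ii\pi\rho\in\HH\), the law \(\bS_{\ii\pi\rho}\) is invariant by Lemma~\ref{LemIBP}. Let \(s_t\) be a stationary flow with this marginal. The function \(s_t(\cdot+a)\) is the element of \(\cN_0\) with translated poles and limit \(\ii\pi\rho\) at \(\ii\infty\). By translation invariance of \(\Sine_\beta\), the flow \(v+s_t(\cdot+vt)\) thus has law \(\bS_m\) at all times, so \(\bS_m\) is invariant. Mixtures of invariant laws are invariant. Lemma~\ref{LemAbel} identifies \(\nu\).
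\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorMain}]
Lemma~\ref{LemIBP} gives (i)\(\Rightarrow\)(ii). Under (ii), Lemma~\ref{LemAbel} forces \(\Re m=0\) for \(\nu\)-almost every \(m\), which gives (iii). The implication (iii)\(\Rightarrow\)(i) was noted after Proposition~\ref{PropInputs}.
\end{proof}

\section{Deterministic boundary conditions}\label{SectionBoundary}

We prove Theorem~\ref{ThmBoundary} by passing from scale \(R\) to scale one and then applying Theorem~\ref{ThmMain}. Fix a balanced \(\bg\) of density \(\rho>0\). Below, \(s\) is the Stieltjes transform of a sample from \(\sG_R^{\bg}\). Note that \(|s(\ii R)|\leq C\) deterministically for large \(R\).

\subsection{Convergence of the Gibbs measures}

\begin{lem}\label{LemMacro}
As \(R\to\infty\), \(s(R\,\cdot)\to\ii\pi\rho\) in probability, locally uniformly on \(\HH\).
\end{lem}

\begin{proof}
This is the classical energy argument, as in \cite{BAG}. By Lemma~\ref{LemAbel}, \(R^{-1}\bg(R\,\cdot)\) converges vaguely to \(\rho\,\mathrm{Leb}\). It suffices to show that the measure \(\mu=R^{-1}\sum_i\delta_{x_i/R}\) of the resampled points converges in probability to \(\mu_*=\rho\,\mathrm{Leb}_{[-1,1]}\).

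Put \(U_R(u)=-(\beta R)^{-1}\log\omega(Ru)\). Its derivative is the Stieltjes transform of the exterior points at \(Ru\), so \(U_R\) is convex. This transform is \(s_{\bg}\) minus the interior part. By Lemma~\ref{LemAbel} and Vitali's theorem on \(\CC\setminus\{u\in\R:|u|\geq1\}\), we get \(U_R'(u)\to\rho\log\frac{1+u}{1-u}\) locally uniformly on \((-1,1)\). So \(U_R\) converges locally uniformly to \(U(u)=\int\log|u-u'|\,\mu_*(\dd u')+\text{const}\). By convexity, \(U_R\geq U-o(1)\) uniformly on \([-1,1]\).

The density of the points \(x_i/R\) is proportional to \(\exp(-\beta R^2\cE_R(\mu))\), where
\[
 \cE_R(\mu)=-\frac12\iint_{u\neq u'}\log|u-u'|\,\dd\mu\,\dd\mu+\int U_R\,\dd\mu .
\]
Define \(\cE\) in the same way, with \(U\) and with the diagonal included. On measures of mass \(2\rho\), the difference \(\cE(\mu)-\cE(\mu_*)\) is half the logarithmic energy of \(\mu-\mu_*\). It is positive unless \(\mu=\mu_*\).

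Truncating the logarithm shows that \(\liminf\cE_R(\mu_R)\geq\cE(\mu)\) whenever such empirical measures \(\mu_R\) converge to \(\mu\). By compactness, outside any neighbourhood of \(\mu_*\) we have \(\cE_R\geq\cE(\mu_*)+\delta\) for some \(\delta>0\) and all large \(R\). On the other hand, apply Jensen's inequality with independent uniform points in \([-a,a]\), and let \(a\uparrow1\). The normalising constant is then at least \(\exp(-\beta R^2(\cE(\mu_*)+o(1)))\). As the volume of \([-1,1]^n\) is \(\ee^{O(R)}\), the claim follows.
\end{proof}

\begin{lem}\label{LemMicro}
For \(q\in\N\) and \(\eta\geq1\),
\[
 \limsup_{R\to\infty}\|s(\ii\eta)-\ii\pi\rho\|_{2q}\leq C_{q,\rho}/\eta .
\]
Moreover, the law of \(s\) converges to \(\bS_{\ii\pi\rho}\).
\end{lem}

\begin{proof}
Put \(z=\ii\eta\), \(X=s(z)^2+\pi^2\rho^2\) and \(\phi(x)=\chi(x/R)/(x-z)\). Let \(\tilde\chi\) be an extension of \(\chi\) as in Section~\ref{SectionSetting}, equal to one near \(0\). For large \(R\), the Cauchy--Pompeiu formula represents \(\phi\) as in Lemma~\ref{LemB}(a), with the measure
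\[
 \delta_z+\frac{\bar\partial_w[\tilde\chi(w/R)]}{\pi(w-z)}\,\dd^2w
\]
of mass zero. Hence \(\cB_\phi=-X/2-\kappa s'(z)+Q_R\), where
\[
 Q_R=-\frac1\pi\int\frac{\bar\partial\tilde\chi(w)}{w-z/R}\Big(\ell(Rw)+\frac{\pi^2\rho^2}2\Big)\dd^2w .
\]
On the support of \(\tilde\chi\) we have \(|\ell(Rw)|\leq C|\Im w|^{-2}\). So \(Q_R\) is bounded, and it tends to zero in probability by Lemma~\ref{LemMacro}.

Apply \eqref{EqIBP} to \(F=X^{q-1}\bar X^q\). Since \(|\phi|\leq1/\eta\), both \(|D_\phi X|\) and \(|D_\phi\bar X|\) are at most \(2|s(z)|^2/\eta^2\). Thus
\[
 \E|X|^{2q}\leq C_q\,\E\Big[|X|^{2q-1}\Big(|Q_R|+\frac{|s(z)|}\eta\Big)+|X|^{2q-2}\frac{|s(z)|^2}{\eta^2}\Big].
\]
As \(|s(z)|^2\leq|X|+\pi^2\rho^2\), Young's inequality gives \(\|X\|_{2q}\leq C_{q,\rho}(\|Q_R\|_{2q}+1/\eta)\). Since \(|s(z)+\ii\pi\rho|\geq\pi\rho\), the first claim follows.

In particular the laws of \(s\) are tight. Under any limit point, \(s(\ii y)\to\ii\pi\rho\) in probability, so \(\cc=0\). Identity \eqref{EqIBP} passes to the limit for \(F\in\cD\) and \(\phi\in C_c^\infty\), because the integrand is bounded and continuous. By Lemma~\ref{LemIBP} the limit is invariant, and by Theorem~\ref{ThmMain} it is \(\bS_{\ii\pi\rho}\).
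\end{proof}

\subsection{Convergence of the correlation functions}

\begin{proof}[Proof of Theorem~\ref{ThmBoundary}]
Weak convergence is contained in Lemma~\ref{LemMicro}. Fix \(K>3\). For \(s\in\cN\), let \(u_1,\ldots,u_n\) be its poles in \([-K,K]\) and put \(r=s-\sum_a(u_a-\cdot)^{-1}\). Let \(\varrho_k(\cdot\,;s)\) be the \(k\)-point function of the density \eqref{EqKernel} on \([-K,K]^n\) with weight \(\exp(-\beta\int_0^xr)\). We regard it as an element of \(C([-K+2,K-2]^k)\).

For \(R>K\), conditioning on the exterior of \([-K,K]\) shows that the \(k\)-point function of \(\sG_R^{\bg}\) on this cube is \(\E\,\varrho_k(\cdot\,;s)\). The same formula holds for \(\Sine_\beta^\rho\), by its DLR equation. The map \(s\mapsto\varrho_k(\cdot\,;s)\) is continuous wherever \(s\) has no pole at \(\pm K\), and thus \(\bS_{\ii\pi\rho}\)-almost everywhere. By Lemma~\ref{LemMicro} and uniform integrability, it is enough to prove
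\begin{equation}\label{EqCorrelationBound}
 \|\varrho_k(\cdot\,;s)\|_\infty\leq C_{k,K}(1+|s(\ii)|)^{4k}.
\end{equation}

By \eqref{EqNev}, both \(n\) and \(\sup_{|x|\leq K-1}|r(x)|\) are at most \(A=C_K(1+|s(\ii)|)\geq1\). As a function of one coordinate, the joint density is the weight times \(|p|^\beta\), where \(p\) is a polynomial of degree less than \(n\). Let \(I\) be an interval of length \(1/A\) containing a given point of \([-K+2,K-2]\). On \(I\) the weight varies by a factor at most \(\ee^\beta\). By Markov's inequality for polynomials, \(|p|\geq\frac12\sup_I|p|\) on a subinterval of length \(1/(4n^2A)\). So the density at the given point is at most \(Cn^2A\) times its integral in that coordinate. Doing this in \(k\) coordinates and integrating out the others gives \(\varrho_k\leq n^k(Cn^2A)^k\). This proves \eqref{EqCorrelationBound}.
\end{proof}

\section{Other formulations and non-reversible examples}\label{SectionOther}

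We end by relating Definition~\ref{DefInvariant} to formulations with local test functions. By It\^o's formula, the unlabelled form of \eqref{EqDBM} with principal value drift is the following requirement on a vaguely continuous process of balanced configurations:
\begin{equation}\label{EqWeak}
 \begin{gathered}
 \text{for real }f\in C_c^\infty,\ \ \bg_t(f)\text{ has drift }\cB_{f'}(s_{\bg_t})\\
 \text{and rate of quadratic variation }\sigma^2\bg_t(f'^2).
 \end{gathered}
\end{equation}
Let \(\mathcal L\) be the corresponding generator on functions \(\Phi(\bg(f_1),\ldots,\bg(f_k))\) with \(\Phi\in C_b^\infty\) and \(f_j\in C_c^\infty\).

\begin{prop}
A point process \(\bP\) carried by balanced configurations is invariant, and hence a mixture of the \(\Sine_\beta^\rho\), in each of the following cases.

\textup{(a)} It is the law at every time of a solution of \eqref{EqWeak} for which the limit defining \(s_{\bg_t}(\ii)\) is almost surely locally uniform in \(t\).

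\textup{(b)} \(\E_\bP[\mathcal LF]=0\) for all \(F\) as above, and \(\sup_{y\geq1}\E_\bP|s_{\bg}(\ii y)|^2<\infty\).
\end{prop}

\begin{proof}
Write \(\langle\cdot\rangle_Y\) for the average over \(y\in[Y,2Y]\). In both cases Lemma~\ref{LemB}(b) extends the class of test functions to the real and imaginary parts of
\[
 f_Y(x)=\frac1{x-z}-\Big\langle\frac{x+z}{x^2+y^2}\Big\rangle_Y=O(|x|^{-3}).
\]
By Lemma~\ref{LemB}(a),
\begin{align*}
 \bg(f_Y)&=s(z)-\big\langle\Re s(\ii y)+zy^{-1}\Im s(\ii y)\big\rangle_Y,\\
 \cB_{f_Y'}&=\ell'(z)-\big\langle\Re\ell'(\ii y)+zy^{-1}\Im\ell'(\ii y)\big\rangle_Y .
\end{align*}
Here \(\Re\ell'(\ii y)=\partial_y\Im\ell(\ii y)\). By Lemma~\ref{LemAbel} and \eqref{EqBasic}, both \(\Im\ell(\ii y)\) and \(\ell'(\ii y)\) are \(o(y)\). So the two averages tend to zero as \(Y\to\infty\), as does \(\sum_{x\in\bg}|f_Y'(x)+(x-z)^{-2}|^2\).

In case (a) these limits, like those in Lemma~\ref{LemAbel}, are locally uniform in \(t\). Then \(s_{\bg_t}\) is a flow with constant marginal, and that marginal is invariant. In case (b) the drift and the bracket coefficients converge in \(\mathrm L^1\), since \(\E|\ell'(\ii y)|\leq C/y\). Passing to the limit in \(\E_\bP[\mathcal LF]=0\) gives \(\E_\bP[\cA F]=0\).
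\end{proof}

Finally, let \(m=v+\ii\pi\rho\) with \(v\neq0\) and \(\rho>0\). We have \(\cB_\phi(s+v)=\cB_\phi(s)-v\bg(\phi)\). Under the invariant law \(\bS_m\), the left side of \eqref{EqIBP} is therefore \(-v\,\E[F\bg(\phi)]\), which is not identically zero. By Theorem~\ref{ThmMain}, such a uniform current is the only way in which an invariant law can fail detailed balance.

\end{document}
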